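\documentclass[a4paper,11pt]{article}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pre}{Pre}
\DeclareMathOperator{\post}{Post}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\Maj}{Maj}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\Q}{{\{0,1\}}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\calP}{\mathcal{P}}

\title{Directional Affine Extractors with Negligible Bias\\ for Polylogarithmic Dimension}
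\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A branching program with $\bbF_2$ linear queries is \emph{read-once} if no path contains linearly dependent queries. Gryaznov, Pudl\'ak and Talebanfard (CCC'22) introduced this model together with its \emph{weakly} and \emph{strongly} read-once restrictions. For the latter they proved an average-case lower bound of $2^{n/3-o(n)}$ by means of directional affine extractors. We obtain two improvements.

\begin{itemize}
\item {\bf Average-case complexity.} For every $\epsilon$ we construct an explicit directional affine extractor with bias $\epsilon$ for dimension $\polylog(n/\epsilon)$. For negligible bias, the best previous dimension was $O(n/\log n)$. As a consequence, we get an explicit function that strongly read-once programs of size $2^{n-\polylog(n/\epsilon)}$ cannot compute on more than a $\frac12+\epsilon$ fraction of the inputs.

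\item {\bf Worst-case complexity.} We prove an exponential lower bound for the read-once model with neither restriction: testing whether $z=y^3$ in $\bbF_{2^{n/2}}$ requires size $\Omega(2^{n/8})$. For weakly read-once programs the same function requires size $\Omega(2^{n/4})$.
\end{itemize}
\end{abstract}

\section{Introduction}

Many lower bounds for models with parity queries rest on functions that remain unpredictable on every large affine subspace. The dimension that such a function can handle governs the size of the programs it defeats, and its bias governs how well those programs can approximate it. Explicit constructions have so far achieved either a very small dimension or a very small bias. The main goal of this paper is to achieve both at once.

\bigskip
\noindent{\bf Affine extractors.} An affine extractor for dimension $d$ is a Boolean function that is nearly balanced on all affine subspaces of $\bbF_2^n$ of that dimension. A random function has bias $\epsilon$ for dimension $O(\log(n/\epsilon))$. Bourgain~\cite{Bou07} gave explicit functions with exponentially small bias for every linear dimension. The dimension was then made slightly sublinear~\cite{Yeh11,Li11,LZ24a}, and the best bound we know of with negligible bias is $O(n/\log n)$, due to Li and Zhong~\cite{LZ26}. A second line of work reaches polylogarithmic and even logarithmic dimension~\cite{Li16,CGL21,Li23}, but its bias is at best inverse polynomial. Two-source extractors show a similar divide. See Li~\cite{Li26} for recent progress there, including a report of unpublished work of Doron and Goodman for entropy $n^{1-\alpha}$ with some constant $\alpha>0$.

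\bigskip
\noindent{\bf Hardness for linear branching programs.} Extending a result of Cohen and Shinkar~\cite{CS16} on parity decision trees, Gryaznov, Pudl\'ak and Talebanfard~\cite{GPT22} showed that a function is hard on average for strongly read-once linear branching programs (BPs) if all of its directional derivatives are affine extractors. They constructed such a \emph{directional affine extractor} for dimension slightly above $2n/3$ and asked for smaller dimension.

Subsequent bounds follow the two lines above. Chattopadhyay and Liao~\cite{CL23} obtained size $2^{n-\polylog n}$ with correlation $n^{-\Omega(1)}$, and Li~\cite{Li23} obtained size $2^{n-O(\log n)}$ with constant correlation. Directional affine extractors for polylogarithmic dimension and bias $n^{-\Omega(1)}$ follow from~\cite{LZ24b}. With negligible correlation, Li and Zhong first reached size $2^{n-o(n)}$~\cite{LZ24a}. Their recent extractor~\cite{LZ26} gives size $2^{n-O(n/\log n)}$ with correlation $2^{-n^{1-\gamma}}$, for any constant $0<\gamma<1$. That paper also proves exponential average-case bounds for weakly read-once BPs, and a worst-case bound of $2^{2n/15-O(1)}$ for the function of~\cite{GPT22}.

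\subsection{Our contributions}

Our main result (Theorem~\ref{thm:main}) is a polynomial-time computable directional affine extractor with bias $\epsilon$ for dimension
\[
  d=O\bigl(\log^{60}(n/\epsilon)\bigr).
\]
We have not tried to optimize the exponent. To our knowledge, negligible bias for polylogarithmic dimension is new even for ordinary affine extractors.

It follows that strongly read-once BPs need size $2^{n-O(\log^{60}(n/\epsilon))}$ to gain advantage $\epsilon$ in computing an explicit function (Corollary~\ref{cor:main}). For negligible $\epsilon$, such as $n^{-\log n}$, this lowers the loss in the exponent from $O(n/\log n)$ to $\polylog n$. The result does not cover every range of parameters. It is vacuous for $\epsilon<2^{-n^{1/60}}$, where~\cite{LZ26} still applies, and for constant $\epsilon$ the bound of~\cite{Li23} is sharper.

We also consider read-once linear BPs in their general form, for which we know of no earlier superpolynomial lower bound for an explicit Boolean function. A short argument gives the worst-case bound $\Omega(2^{n/8})$ (Theorem~\ref{thm:general}). For weakly read-once BPs it improves to $\Omega(2^{n/4})$ (Theorem~\ref{thm:weak}).

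\bigskip
\noindent{\bf The construction.} Following Chattopadhyay and Zuckerman~\cite{CZ19}, the known extractors for small dimension turn the input into polynomially many \emph{rows}. Most rows are good, meaning that they are uniform and have limited independence. The output is a vote among the rows, which the remaining rows can sway with inverse polynomial probability.

We use the rows only to elect a list of $O(\log(n/\epsilon))$ of them. The list contains a good row except with probability at most $\epsilon$, and from any fixed list with a good row it is easy to extract. The difficulty is that the list depends on the same input, so it may be correlated with the extracted bit. The key observation is that, outside a small set of inputs, the outcome of the election is described by polynomial equations of polylogarithmic degree. We therefore end the computation with an XOR of majorities. Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola~\cite{CHLLTV26} recently proved that this function has exponentially small correlation with all such polynomials. Conditioning on the outcome of the election then does no harm.

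The ingredients have earlier sources. The election is a variant of Feige's lightest bin protocol~\cite{Fei99}, which was used for extractors in~\cite{Li13} and for low-error condensers in~\cite{BCDT19}. Low-error affine condensers for polylogarithmic entropy appear in~\cite{DF25}. The rows are made independent by a correlation breaker with advice~\cite{Coh15,CGL16}, in the affine setting of~\cite{Li16,CGL21}. Correlation bounds for polynomials were already used in affine extractors in~\cite{Li11,LZ24a}, where the degrees had to stay below $\log n$. Our contribution is the low-degree description of the election and its use to separate the elected list from the output.

\subsection{Read-once linear branching programs}

We use the definitions of~\cite{GPT22}. A \emph{linear BP} is a directed acyclic graph with one source and with sinks labeled $0$ and $1$. Each inner node queries a linear form over $\bbF_2$ and has one outgoing edge for each answer. An input follows the edges that agree with it, and the output is the label of the sink it reaches. The \emph{size} is the number of nodes.

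For an inner node $v$, let $\pre_v$ be the span of the queries made before $v$ on all paths from the source to $v$. Let $\post_v$ be the span of the queries at $v$ and its descendants.

\begin{definition}
A linear BP is
\begin{itemize}
\item \emph{read-once} if the queries on each path are linearly independent;
\item \emph{weakly read-once} if the query at each inner node $v$ lies outside $\pre_v$;
\item \emph{strongly read-once} if $\pre_v\cap\post_v=\{0\}$ for each inner node $v$.
\end{itemize}
\end{definition}

Provided that no query is the zero form, each of these conditions implies the one above it.

\section{Notation and basic facts}

Logarithms are binary, and we identify $\Q^n$ with $\bbF_2^n$. For a vector space $V\subseteq\bbF_2^n$, we write $V^\perp$ for the space of linear forms that vanish on $V$. The \emph{direction} of an affine subspace $V+a$ is $V$. A map into $\bbF_2^m$ is \emph{surjective on} a set if it sends that set onto $\bbF_2^m$. The fraction of inputs on which $f$ and $g$ differ is $\dist(f,g)$.

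We view $x\in\bbF_2^n$ also as the polynomial $x[X]=\sum_{i=0}^{n-1}x_iX^i$. For $\alpha\in\bbF_{2^r}$ the value $x[\alpha]$ is linear in $x$, and a non-zero $x$ has fewer than $n$ roots. Recall that the linear forms on $\bbF_{2^r}$ are the maps $y\mapsto\Tr(\mu y)$, where $\Tr$ is the trace and only $\mu=0$ gives the zero form. The field $\bbF_{2^r}$ can be constructed in time polynomial in $r$~\cite{Sho90}.

The following way of cutting a program will be used twice.

\begin{lemma}\label{lem:cut}
Let $\calP$ be a linear BP of size $s$, and let $0<d<n$. Then $\Q^n$ has a partition into at most $2s$ sets with the following property. For each set $A$ there are a node $v$ and a $d$-dimensional vector space $V$ such that
\begin{enumerate}
\item $A$ is a union of cosets of $V$, and every input in $A$ passes through $v$;
\item $v$ is a sink, or $V^\perp\subseteq\pre_v$.
\end{enumerate}
\end{lemma}
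\begin{proof}
Call an edge from $u$ to $v$ \emph{critical} if $\dim\pre_u<n-d$ and either $v$ is a sink or $\dim\pre_v\ge n-d$. The spaces $\pre_u$ grow along paths, so each input uses exactly one critical edge. Partition the inputs by this edge.

Whether an input uses the edge depends only on the forms in $\pre_u$ and the query at $u$. These span a space of dimension at most $n-d$, which lies in $\pre_v$ if $v$ is an inner node. Extend it to a space of dimension exactly $n-d$, staying inside $\pre_v$ if $v$ is an inner node, and let this be $V^\perp$.
\end{proof}

\subsection{Affine extractors}

For $f\colon\Q^n\to\Q$ and a set $S$, let $\bias(f|_S)=\bigl|\E_{x\in S}(-1)^{f(x)}\bigr|$, where $x$ is uniform in $S$. We omit $S$ when it is the whole domain. The derivative of $f$ in direction $a$ is $D_af(x)=f(x)+f(x+a)$.

\begin{definition}[\cite{GPT22}]
We call $f$ a \emph{directional affine extractor} for dimension $d$ with bias $\epsilon$ if $\bias(D_af|_S)\le\epsilon$ for all $a\ne0$ and all affine subspaces $S$ of dimension at least $d$.
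\end{definition}

Such an $f$ is also an ordinary affine extractor. Indeed, if $S$ has direction $V$, then
\[
  \bias(f|_S)^2=\E_{a\in V}\E_{x\in S}(-1)^{D_af(x)}\le\epsilon+2^{-d}.
\]

\subsection{Seeded linear maps}

We need small families of linear maps, most of which are surjective on any given large subspace. The first is Trevisan's extractor~\cite{Tre01}, whose analysis is short for subspaces. It uses the designs of Nisan and Wigderson in the following form (see~\cite[Chapter~7]{Vad12}). For $m\ge2$ and $e\ge\log m$, one can construct in time polynomial in $m$ and $e$ sets $I_1,\dots,I_m\subseteq[u]$ of size $e$, with pairwise intersections of size at most $\log m$ and with $u=O(e^2/\log m)$.

\begin{lemma}\label{lem:seeded}
There is an integer constant $c_1\ge1$ such that the following holds for all integers $n\ge1$, $m\ge2$ and $r\ge\log m$. There are linear maps $L_\sigma\colon\bbF_2^n\to\bbF_2^m$, indexed by seeds $\sigma$ of a common length at most $c_1r^2/\log m$ and computable in time polynomial in $n,m,r$, such that for every vector space $V$ with $\dim V\ge m^2+r$,
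\[
  \Pr_\sigma[L_\sigma\text{ is not surjective on }V]\le mn2^{-r}.
\]
\end{lemma}
\begin{proof}
For $\tau=(\alpha,\mu)\in\bbF_{2^r}^2$, define the linear form $q_\tau(x)=\Tr(\mu\cdot x[\alpha])$, as in~\cite{AGHP92}. If $x\neq0$, then $\E_\tau(-1)^{q_\tau(x)}=\Pr_\alpha[x[\alpha]=0]\le(n-1)2^{-r}$. So for every vector space $W$ with $\dim W\ge r$,
\begin{equation}\label{eq:smallbias}
  \Pr_\tau[q_\tau\in W^\perp]=\E_{x\in W}\E_\tau(-1)^{q_\tau(x)}\le n2^{-r}.
\end{equation}

Take a design with $e=2r$. Let the $i$-th coordinate of $L_\sigma$ be $q_\tau$, where $\tau$ consists of the bits of $\sigma$ in $I_i$. If $L_\sigma$ is not surjective on $V$, then some coordinate agrees on $V$ with a linear combination of the others.

Fix $i$ and the bits of $\sigma$ outside $I_i$. Each of the other coordinates now ranges over at most $m$ forms. All of these forms vanish on a fixed subspace $W\subseteq V$ of dimension at least $r$. If coordinate $i$ is a combination of the others on $V$, it vanishes on $W$. Apply~\eqref{eq:smallbias} and sum over $i$.
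\end{proof}

To get a family of polynomial size, we first shorten the input with the rank extractor of Gabizon and Raz~\cite{GR08}.

\begin{lemma}\label{lem:rows}
There is an integer constant $c_2\ge1$ such that the following holds for all large $n$ and all $m\ge\log n$ with $2m^2\le n$. Let $M=2^{c_2\lceil\log n\rceil}$. In time polynomial in $n$ one can construct linear maps $R_1,\dots,R_M\colon\bbF_2^n\to\bbF_2^m$ such that, for every vector space $V$ with $\dim V\ge2m^2$, at least half of them are surjective on $V$.
\end{lemma}
\begin{proof}
Let $\kappa=2m^2$ and $e=\lceil\log(4n\kappa^2)\rceil$. For $\alpha\in\bbF_{2^e}$, let $G_\alpha x=(x[\alpha],x[\alpha^2],\dots,x[\alpha^\kappa])$. This is a linear map into $\bbF_2^{n'}$, where $n'=\kappa e=O(m^3)$.

Choose non-zero $x^1,\dots,x^\kappa\in V$ whose degrees as polynomials satisfy $e_1<\dots<e_\kappa$. In the expansion of $\det(x^j[X^i])_{i,j\in[\kappa]}$, the diagonal term has degree $\sum_i ie_i<n\kappa^2$. By the rearrangement inequality all other terms have smaller degree. So the determinant is a non-zero polynomial, and it vanishes at no more than a quarter of the $\alpha$. For the remaining $\alpha$ we have $\dim G_\alpha V\ge\kappa$.

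Now apply Lemma~\ref{lem:seeded} with input length $n'$ and $r=\lceil\log(4mn')\rceil=O(\log m)$. For large $n$ we have $\kappa\ge m^2+r$, and the seed length is $O(\log m)$. At least half of the maps $L_\sigma G_\alpha$ are surjective on $V$. Their number is a power of two bounded by $n^{O(1)}$, so repeating each equally often gives exactly $M$ maps.
\end{proof}

\subsection{Correlation with polynomials}

Polynomials are over $\bbF_2$. A function computed by a parity decision tree of depth $D$ has degree at most $D$, since it is a sum over leaves of products of at most $D$ affine functions.

The next theorem is the case of $\bbF_2$ in~\cite[Theorem~1]{CHLLTV26}. Since our construction depends on it, we include a proof, for which we claim no novelty.

\begin{theorem}[\cite{CHLLTV26}]\label{thm:corr}
Let $\ell$ be odd, and let $H\colon\Q^{b\ell}\to\Q$ be the XOR of the majorities of $b$ disjoint blocks of $\ell$ bits. If $D\ge1$ and $p$ is a polynomial of degree at most $D$, then $\bias(H+p)\le(4D/\sqrt\ell)^b$.
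\end{theorem}
\begin{proof}
Put $h=(\ell-1)/2$ and $e=D+1$, and consider a single block. Polynomials of degree at most $h$ interpolate every function on the points of Hamming weight at most $h$. By symmetry they also interpolate every function on the other points. Hence the $2^\ell$ functions $x_I=\prod_{i\in I}x_i$ and $\Maj\cdot x_I$, for $|I|\le h$, form a basis of all functions on the block.

Give $x_I$ the \emph{level} $|I|$, and give $\Maj\cdot x_I$ the level $\min(|I|+e,h)$. Multiplying a basis function of level $j$ by a variable gives a combination of basis functions of level at most $j+1$. This is trivial if $j\ge h-1$, and otherwise the product is itself such a basis function. Multiplying by $\Maj$ gives a basis function of level at most $j+e$, with equality exactly when we start from $x_I$ with $|I|\le h-e$. For these $I$, call $x_I$ and $\Maj\cdot x_I$ \emph{partners}. The fraction $\theta$ of basis functions without a partner satisfies
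\[
  \theta\le2e\binom{\ell}{h}2^{-\ell}\le\frac{4D}{\sqrt\ell}.
\]

On $b$ blocks, use the basis of products, with levels added. Call a product $\phi$ \emph{low} if some factor has a partner and the first such factor has the form $x_I$. Let $\phi^*$ be obtained by replacing that factor with its partner. There are $(1-\theta^b)2^{b\ell}/2$ low products.

For low $\phi$ and $\psi$ with the level of $\psi$ at least that of $\phi$, consider the coefficient of $\psi^*$ in $(H+p)\phi$. The term $p\phi$ contributes nothing, as it raises levels by less than $e$. The term $H\phi$ contributes only if $\psi^*$ arises from $\phi$ by replacing one factor $x_I$ with its partner. In that case $\phi$ and $\psi^*$ have the same first block with a partnered factor. They differ in that block, so $\psi=\phi$, and the coefficient is $1$.

Thus, with the low products ordered by level, the matrix of multiplication by $H+p$ has a triangular submatrix with unit diagonal and $(1-\theta^b)2^{b\ell}/2$ rows. The rank of this operator is the number of points where $H+p=1$. So $\Pr[H+p=1]\ge(1-\theta^b)/2$. The same holds for $p+1$, and the bound follows.
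\end{proof}

\section{Sidon sets and worst-case hardness}

This section is independent of the extractor. Let $n$ be a positive multiple of $4$, identify $\Q^n$ with $\bbF_{2^{n/2}}^2$, and put
\[
  B=\{(y,y^3):y\in\bbF_{2^{n/2}}\}.
\]
We use two well-known properties of this set, one for small subspaces and one for large ones.

\begin{lemma}\label{lem:sidon}\leavevmode
\begin{enumerate}
\item Each non-zero vector is the sum of at most one unordered pair of points of $B$. Hence an affine subspace of dimension $e$ contains at most $2^{e/2+1}$ points of $B$.
\item An affine subspace of codimension $n/4$ contains at most $3\cdot2^{n/4}$ points of $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
\noindent1. If $y+y'=\alpha\ne0$, then $y^3+y'^3=\alpha^3+\alpha yy'$. So the sum of the two points determines $y+y'$ and $yy'$, and thus the pair. If a subspace of dimension $e$ contains $k\ge2$ points of $B$, then $k^2/4\le\binom k2\le2^e$.

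\medskip
\noindent2. For $(\alpha,\beta)\neq(0,0)$, let $\Sigma=\sum_y(-1)^{\Tr(\alpha y+\beta y^3)}$. If $\beta=0$, then $\Sigma=0$. Otherwise
\[
  \Sigma^2\le\sum_z\Bigl|\sum_y(-1)^{\Tr(\beta y^2z+\beta yz^2)}\Bigr|
  =\sum_z\Bigl|\sum_y(-1)^{\Tr(y^2(\beta z+\beta^2z^4))}\Bigr|\le4\cdot2^{n/2},
\]
because $\beta z+\beta^2z^4$ has at most four roots. The indicator of the subspace is an average of $2^{n/4}$ signed characters. Summed over $B$, the trivial character contributes $2^{n/4}$ to this average, and the others together contribute at most $2\cdot2^{n/4}$.
\end{proof}

The first bound adapts the rectangle method for ordinary branching programs~\cite{BRS93}.

\begin{theorem}\label{thm:general}
Every read-once linear BP computing the indicator of $B$ has size at least $2^{n/8}/6$.
\end{theorem}
\begin{proof}
Write $\mu$ for density in $\Q^n$. Since $|B|=2^{n/2}$, every accepting path has more than $n/4$ queries. For an inner node $v$, let $A_v$ be the set of inputs that are at $v$ after exactly $n/4$ queries. Let $C_v$ be the set of inputs accepted when the program is started at $v$. Then $B$ is the union of the sets $A_v\cap C_v$.

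Fix $v$ such that $A_v\cap C_v$ is non-empty. The set $A_v$ is a disjoint union of affine subspaces $S$ of codimension $n/4$, one for each path of that length to $v$. The set $C_v$ is a disjoint union of affine subspaces $T$, one for each accepting path from $v$. Any path of the first kind can be continued by any path of the second kind, so their queries are jointly independent. Therefore $\mu(S\cap T)=\mu(S)\mu(T)$ and $\dim T\ge n/4$ for all such $S$ and $T$.

It follows that $\mu(A_v\cap C_v)=\mu(A_v)\mu(C_v)$. Moreover, for any one choice of $S$ and $T$, Lemma~\ref{lem:sidon} gives
\[
  \mu(C_v)=\frac{|C_v\cap S|}{|S|}\le\frac{|B\cap S|}{|S|}\le3\cdot2^{-n/2},
  \qquad
  \mu(A_v)=\frac{|A_v\cap T|}{|T|}\le\frac{|B\cap T|}{|T|}\le2\cdot2^{-n/8}.
\]
As $\mu(B)=2^{-n/2}$, at least $2^{n/8}/6$ nodes are needed to cover $B$.
\end{proof}

\begin{theorem}\label{thm:weak}
Every weakly read-once linear BP computing the indicator of $B$ has size at least $2^{n/4}/6$.
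\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:cut} with $d=n/4$. It suffices to show that each set $A$ contains at most $3\cdot2^{n/4}$ points of $B$. Let $v$ and $V$ belong to $A$, and let $A$ consist of $k$ cosets of $V$.

The queries on any path from $v$ are independent modulo $V^\perp$. Hence a path of length $e$ from $v$ is followed by exactly $2^{d-e}$ points of each coset. So all $k$ cosets contain the same number $t$ of points of $B$.

If $t\ge2$, the pairs of such points within a coset have distinct sums, all in $V$. Then $k\binom t2\le2^d$, and so $kt\le2^{d+1}$. If $t=1$, there is only one accepting path from $v$, and its length is $d$. Then $A\cap B$ lies in an affine subspace of codimension $n/4$, and Lemma~\ref{lem:sidon} applies.
\end{proof}

\section{Directional affine extractors for polylogarithmic dimension}

Let $n$ be large, let $0<\epsilon\le\frac12$, and put $\lambda=\lceil\log(n/\epsilon)\rceil$. Take $M$ from Lemma~\ref{lem:rows}, so that $\log M=O(\lambda)$. Let $w$ be the least power of two with $w\ge2(\log M+\lambda+5)$. The remaining parameters are defined in the following order:
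\begin{align*}
  t&=6w=O(\lambda), & b&=2t\log M=O(\lambda^2),\\
  r&=b+3\lceil\log n\rceil=O(\lambda^2), & k&=1+2(\log M+2r)=O(\lambda^2),\\
  u&=c_1r^2=O(\lambda^4), & m&=c_1(r+tu)^2=O(\lambda^{10}),\\
  D_0&=(k+2)m=O(\lambda^{12}), & D&=w(w+1)D_0=O(\lambda^{14}),\\
  N&=b(64D^2+1)=O(\lambda^{30}), & d&=2N^2=O(\lambda^{60}).
\end{align*}
We also use the two error terms
\[
  \eta=2^{-b}=M^{-2t},\qquad \gamma=M2^{-w/2}\le\epsilon/32.
\]
If $d>n$, every function is an extractor for dimension $d$, so we assume $d\le n$. In particular $m$, $N$ and $k+t$ are at most $n$.

We need the following objects.
\begin{itemize}
\item The maps $R_1,\dots,R_M\colon\bbF_2^n\to\bbF_2^m$ of Lemma~\ref{lem:rows}.
\item Three families from Lemma~\ref{lem:seeded}, with seeds padded by unused bits. The family $L^0$ has parameter $r$, seeds of $u$ bits and outputs of $m$ bits. The family $L^1$ has parameter $r+tu$, seeds of $m$ bits and outputs of $m$ bits. The family $L^*$ has parameter $r$, seeds of $m$ bits and outputs of $N$ bits.
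\item The function $H\colon\Q^N\to\Q$ of Theorem~\ref{thm:corr}, with $\ell=64D^2+1$. It satisfies $\bias(H+p)\le\eta$ whenever $\deg p\le D$.
\end{itemize}
We have $d-3N\ge N^2+N$ and $r+tu\le m\le N$. So on any vector space of dimension at least $d-3N$, the fraction of seeds that fail to give a surjective map is at most
\begin{equation}\label{eq:fail}
  \eta/n\quad\text{for $L^0$ and $L^*$},\qquad 2^{-tu}\eta/n\quad\text{for $L^1$}.
\end{equation}

For the analysis, fix an affine subspace $S$ of dimension at least $d$. Call $j\in[M]$ \emph{good} if $R_j$ is surjective on the direction of $S$, and let $G$ be the set of good indices. Then $|G|\ge M/2$. None of the functions defined below depends on $S$, apart from those introduced inside proofs.

\subsection{Independent rows}

For $j\in[M]$, the \emph{row} $\zeta_j(x)\in\Q^m$ is computed as follows.
\begin{enumerate}
\item Let $z_0=R_jx$, and let $y\in\bbF_{2^r}$ consist of the first $r$ bits of $z_0$.
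\item Write $(j,y,x[y])$ as a string $\omega$ of $\log M+2r$ bits. The \emph{advice} $\alpha\in\Q^k$ is the bit $1$, followed by $\omega$, followed by the bitwise complement of $\omega$.
\item For $\nu=1,\dots,k$, let the seed $\sigma_\nu$ be all of $z_{\nu-1}$ if $\alpha_\nu=1$, and its first $u$ bits if $\alpha_\nu=0$. Put $z_\nu=L^{\alpha_\nu}_{\sigma_\nu}x$.
\item Output $\zeta_j(x)=z_k$.
\end{enumerate}
This is a parity decision tree of depth at most $m+r+km\le D_0$.

A long seed keeps most of its entropy after a few short seeds have been fixed. So a row becomes independent of another at a step where it uses a long seed and the other uses a short one. The next lemma shows that this independence persists.

\begin{lemma}\label{lem:breaker}
Let $j$ be good. Let $(j_1,a_1),\dots,(j_{t'},a_{t'})\in[M]\times\Q^n$, with $t'\le t$, all be different from $(j,0)$. Then $S$ has a partition into affine subspaces of codimension at most $(t+1)D_0$ in $S$ such that, except on parts covering at most an $\eta$ fraction of $S$,
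\begin{itemize}
\item $\zeta_j$ is affine and surjective on the part, and
\item each function $x\mapsto\zeta_{j_i}(x+a_i)$ is constant on the part.
\end{itemize}
\end{lemma}
\begin{proof}
Put $(j_0,a_0)=(j,0)$. A superscript $i$ will mark the values that occur in the computation of $\zeta_{j_i}(x+a_i)$.

Split $S$ according to the values of all $y^i$, and then according to the values of all $(x+a_i)[y^i]$. Call the resulting partition $\Pi_0$. Its parts are affine subspaces of codimension at most $2r(t+1)\le tu$ in $S$, and all advice strings are constant on each part.

For $\nu=1,\dots,k$, obtain $\Pi_\nu$ from $\Pi_{\nu-1}$ by splitting according to the values of $z^0_{\nu-1},\dots,z^{t'}_{\nu-1}$. On a part of $\Pi_\nu$ the seeds $\sigma^i_\nu$ are constant, so the functions $z^i_\nu$ are affine. By induction all parts are affine subspaces. Even after we also fix the values of all $z^i_k$, the codimension in $S$ is at most
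\[
  2r(t+1)+(k+1)(t+1)m\le(t+1)D_0\le N.
\]
Hence~\eqref{eq:fail} applies to all spaces that appear in this proof.

On a given part, let $I_\nu$ be the set of $i\ge1$ such that, at some position among the first $\nu$, the string $\alpha^0$ has a $1$ and $\alpha^i$ has a $0$. For $\nu\ge1$, call a part of $\Pi_\nu$ \emph{clean} if, for uniform $x$ in that part, $z^0_\nu$ is uniform and independent of the tuple $(z^i_\nu)_{i\in I_\nu}$. All parts of $\Pi_0$ count as clean.

\begin{claim}
If $S'$ is a clean part of $\Pi_{\nu-1}$, then all but an $\eta/n$ fraction of $S'$ lies in clean parts of $\Pi_\nu$.
\end{claim}
\begin{proof}
The parts of $\Pi_\nu$ inside $S'$ are the fibers of an affine map, so they have a common direction $W$. Take $x$ uniform in $S'$ and condition on the seeds $\sigma^i_\nu$ for $i\in I_\nu$. This determines the space
\[
  W'=W\cap\bigcap_{i\in I_\nu}\ker L^{\alpha^i_\nu}_{\sigma^i_\nu}.
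\]
The part containing $x$ is clean exactly when $L^{\alpha^0_\nu}_{\sigma^0_\nu}$ is surjective on $W'$. It remains to find the conditional distribution of $\sigma^0_\nu$.

Suppose that $\alpha^0_\nu=0$. Then $\nu\ge2$ and $I_\nu=I_{\nu-1}$. Since $S'$ is clean, $\sigma^0_\nu$ is still uniform, and~\eqref{eq:fail} bounds the probability of failure by $\eta/n$.

Suppose that $\alpha^0_\nu=1$ and $\nu\ge2$. Given the seeds with $i\in I_{\nu-1}$, the seed $\sigma^0_\nu=z^0_{\nu-1}$ is uniform. Each seed with $i\in I_\nu\setminus I_{\nu-1}$ has only $u$ bits, so fixing these imposes at most $tu$ further affine equations. Thus $\sigma^0_\nu$ is uniform on an affine subspace of $\Q^m$ of codimension at most $tu$.

The same conclusion holds for $\nu=1$. In that case $\alpha^0_1=1$ and $I_1=\emptyset$, the map $z^0_0=R_jx$ is surjective on $S$, and $S'$ has codimension at most $tu$ in $S$. In both of the last two cases, \eqref{eq:fail} bounds the probability of failure by $2^{tu}\cdot2^{-tu}\eta/n$.
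\end{proof}

By the claim, all but a $k\eta/n$ fraction of $S$ lies in clean parts of $\Pi_k$.

Now consider the event $\alpha^i=\alpha^0$ for some fixed $i\ge1$. It requires $j_i=j$, and hence $a_i\ne0$. It also requires $y^i=y^0$ and $(x+a_i)[y^0]=x[y^0]$, that is, $a_i[y^0]=0$. As $y^0$ is uniform for $x\in S$, the event has probability at most $n2^{-r}\le\eta/n$. If $\alpha^i\ne\alpha^0$, then $i\in I_k$, because the advice contains both $\omega$ and its complement.

So, apart from a fraction $(k+t)\eta/n\le\eta$, the points of $S$ lie in clean parts of $\Pi_k$ with $I_k=[t']$. Splitting $\Pi_k$ according to the values of $z^1_k,\dots,z^{t'}_k$ gives the required partition.
\end{proof}

\subsection{Electing a short list}

There are $M/w$ \emph{bins}, indexed by the strings $\beta$ of length $\log(M/w)$ in lexicographic order. Put
\[
  \Bin_\beta(x)=\{j\in[M]:\zeta_j(x)\text{ begins with }\beta\}.
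\]
A bin is \emph{heavy} if it has more than $w$ elements. The average size of a bin is $w$, so not all bins are heavy. The \emph{elected list} $J(x)$ is the content of the first bin that is not heavy.

\begin{lemma}\label{lem:election}
$\Pr_{x\in S}[J(x)\cap G=\emptyset]\le3\gamma$.
\end{lemma}
\begin{proof}
We show that with high probability every bin meets $G$. Fix $\beta$ and put $\rho=w/M$. Let $U\subseteq G$ with $1\le|U|\le t$, and let $j\in U$. Lemma~\ref{lem:breaker}, applied to the pairs $(j',0)$ for $j'\in U\setminus\{j\}$, gives
\[
  \bigl|\Pr[U\subseteq\Bin_\beta]-\rho\Pr[U\setminus\{j\}\subseteq\Bin_\beta]\bigr|\le\eta.
\]
By induction, $\Pr[U\subseteq\Bin_\beta]$ is within $t\eta$ of $\rho^{|U|}$. There are at most $M^t$ such sets $U$.

Since $t$ is even, we can apply the Bonferroni inequalities, first to these events and then to independent events of probability $\rho$:
\begin{align*}
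  \Pr[G\cap\Bin_\beta=\emptyset]
  &\le\sum_{i=0}^t(-1)^i\binom{|G|}{i}\rho^i+tM^t\eta\\
  &\le(1-\rho)^{|G|}+\binom{|G|}{t}\rho^t+tM^{-t}\\
  &\le e^{-w/2}+(ew/t)^t+tM^{-t}\le3\cdot2^{-w/2}.
\end{align*}
A union bound over the bins finishes the proof.
\end{proof}

Next we describe the election by equations of low degree, using Razborov's approximation of the OR function~\cite{Raz87}. Let $\Omega$ be the set of pairs $(\beta,I)$, where $\beta$ is a bin and $I\subseteq[M]$ has at most $w$ elements. Then $|\Omega|\le(M/w)(M^w+1)\le M^{w+1}$.

\begin{lemma}\label{lem:degree}
For every $a\in\Q^n$ there are pairwise disjoint sets $Y_{\beta,I}\subseteq\Q^n$, indexed by $\Omega$, with the following properties.
\begin{enumerate}
\item Each set is the common zero set of polynomials of degree at most $D$.
\item For all but a $2\gamma$ fraction of $x\in S$, there are bins $\beta,\beta'$ with $x\in Y_{\beta,J(x)}$ and $x+a\in Y_{\beta',J(x+a)}$.
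\end{enumerate}
\end{lemma}
\begin{proof}
Let $\chi_{j,\beta}(x)$ be the indicator of $j\in\Bin_\beta(x)$. It has degree at most $D_0$. The bin $\beta$ is heavy exactly when one of the products $\prod_{j\in U}\chi_{j,\beta}$ with $|U|=w+1$ equals $1$.

Choose $w$ independent uniformly random linear combinations $P_1,\dots,P_w$ of these products, and put $h_\beta=1+\prod_{i=1}^w(1+P_i)$. Its degree is at most $w(w+1)D_0=D$. For each $x$, the value $h_\beta(x)$ differs from the indicator that $\Bin_\beta(x)$ is heavy with probability at most $2^{-w}$. By averaging, we can fix all $h_\beta$ so that they are all correct at both $x$ and $x+a$, for all but a fraction $2M2^{-w}\le2\gamma$ of $x\in S$.

Define $Y_{\beta,I}$ by the equations
\[
  h_{\beta'}=1\ \ (\beta'<\beta),\qquad h_\beta=0,\qquad
  \chi_{j,\beta}=1\ \ (j\in I),\qquad\chi_{j,\beta}=0\ \ (j\notin I).
\]
These sets are pairwise disjoint. If all $h_\beta$ are correct at a point, then that point lies in the set indexed by its first bin that is not heavy and the content of that bin.
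\end{proof}

\subsection{The extractor}

For $I\subseteq[M]$, define
\[
  Z_I(x)=\sum_{j\in I}\zeta_j(x),\qquad g_I(x)=H\bigl(L^*_{Z_I(x)}x\bigr).
\]
We first analyze these functions for lists that do not depend on the input.

\begin{lemma}\label{lem:fixed}
Let $I,I'\subseteq[M]$ have at most $w$ elements each, with $I\cap G\neq\emptyset$. For every $a\ne0$ and every polynomial $p$ of degree at most $D$,
\[
  \Bigl|\E_{x\in S}(-1)^{g_I(x)+g_{I'}(x+a)+p(x)}\Bigr|\le3\eta.
\]
\end{lemma}
\begin{proof}
Choose $j\in I\cap G$. Apply Lemma~\ref{lem:breaker} to the pairs $(j',0)$ for $j'\in I\setminus\{j\}$ and $(j',a)$ for $j'\in I'$. The exceptional parts contribute at most $\eta$. On any other part $S'$, the function $Z_I$ is affine and surjective, and $Z_{I'}(x+a)$ is a constant $\sigma'$.

Let $W$ consist of the vectors in the direction of $S'$ on which both the linear part of $Z_I|_{S'}$ and the map $L^*_{\sigma'}$ vanish. Then
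\[
  \dim W\ge d-(t+1)D_0-m-N\ge d-3N.
\]
On each coset of $W$ in $S'$, the value $g_{I'}(x+a)$ is constant, and $Z_I(x)$ is a constant $\sigma$. For a uniformly chosen coset, $\sigma$ is uniform. By~\eqref{eq:fail}, the map $L^*_\sigma$ is therefore surjective on $W$ for all but an $\eta$ fraction of the cosets.

Fix a coset for which it is surjective, and choose $W_0\subseteq W$ that $L^*_\sigma$ maps bijectively onto $\bbF_2^N$. Split the coset into cosets of $W_0$. On each of these, $z=L^*_\sigma x$ is an affine coordinate system. In these coordinates $g_I(x)=H(z)$, and the rest of the exponent is a polynomial in $z$ of degree at most $D$. By Theorem~\ref{thm:corr}, the bias there is at most $\eta$. The three contributions add up to $3\eta$.
\end{proof}

Our extractor applies $g_I$ to the elected list.

\begin{theorem}\label{thm:main}
For all sufficiently large $n$ and all $0<\epsilon\le\frac12$, there is a directional affine extractor $f\colon\Q^n\to\Q$ with bias $\epsilon$ for dimension $d=O(\log^{60}(n/\epsilon))$. It is computable in time polynomial in $n$, uniformly in $\epsilon$.
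\end{theorem}
\begin{proof}
As noted above, we may assume $d\le n$. Put
\[
  f(x)=g_{J(x)}(x).
\]
There are $M=n^{O(1)}$ rows, and all lengths are at most $n$, so $f$ is computable in polynomial time.

Let $S$ be any affine subspace of dimension at least $d$, and let $a\ne0$. Take the sets of Lemma~\ref{lem:degree} and define
\[
  F(x)=\sum_{\substack{(\beta,I),\,(\beta',I')\in\Omega\\ I\cap G\ne\emptyset}}
  \mathbf 1[x\in Y_{\beta,I}]\cdot\mathbf 1[x+a\in Y_{\beta',I'}]\cdot(-1)^{g_I(x)+g_{I'}(x+a)}.
\]
At most one term is non-zero at any point, so $|F|\le1$. By Lemmas~\ref{lem:election} and~\ref{lem:degree}, we have $F(x)=(-1)^{D_af(x)}$ for all but a $5\gamma$ fraction of $x\in S$. Hence
\begin{equation}\label{eq:approx}
  \bias(D_af|_S)\le\bigl|\E_{x\in S}F(x)\bigr|+10\gamma.
\end{equation}

Consider one term of $F$. The product of its two indicators is the indicator of the common zero set of some polynomials of degree at most $D$. It therefore equals the average of $(-1)^{p(x)}$ over all $p$ in the linear span of these polynomials. By Lemma~\ref{lem:fixed}, the expectation of the term over $S$ has absolute value at most $3\eta$.

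There are at most $|\Omega|^2\le M^{2w+2}\le M^t$ terms. Thus
\[
  \bigl|\E_{x\in S}F(x)\bigr|\le3M^t\eta=3M^{-t}\le3\gamma.
\]
Together with~\eqref{eq:approx}, this gives $\bias(D_af|_S)\le13\gamma\le\epsilon$.
\end{proof}

\section{Average-case lower bound}

The passage from directional affine extractors to average-case hardness is due to Gryaznov, Pudl\'ak and Talebanfard~\cite{GPT22}. We give a short proof of their bound, based on Lemma~\ref{lem:cut}.

\begin{theorem}[\cite{GPT22}]\label{thm:avg}
Let $0<d<n$, and let $f\colon\Q^n\to\Q$ be a directional affine extractor for dimension $d$ with bias $\epsilon$. If $g$ is computed by a strongly read-once linear BP of size $s$, then
\[
  \bias(f+g)\le\sqrt{\epsilon+s\,2^{d+1-n}}.
\]
\end{theorem}
\begin{proof}
Take a set $A$ from Lemma~\ref{lem:cut}, with its node $v$ and space $V$. Put $\post_v=\{0\}$ if $v$ is a sink. In either case $V^\perp\cap\post_v=\{0\}$, so every coset of $V$ contains a point at which all forms in $\post_v$ vanish. Write $A$ as the disjoint union of cosets $V+a_1,\dots,V+a_{k_A}$ with such representatives.

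For $x\in V$, all the inputs $x+a_i$ reach $v$ and then give the same answers. So $g(x+a_i)$ does not depend on $i$. By the Cauchy--Schwarz inequality,
\begin{align*}
  \Bigl|\sum_{x\in A}(-1)^{f(x)+g(x)}\Bigr|
  &\le\sum_{x\in V}\Bigl|\sum_i(-1)^{f(x+a_i)}\Bigr|\\
  &\le\Bigl(2^d\sum_{i,j}\sum_{x\in V+a_i}(-1)^{D_{a_i+a_j}f(x)}\Bigr)^{1/2}
  \le2^d\sqrt{k_A(1+\epsilon k_A)}.
\end{align*}
There are at most $2s$ sets $A$, and $\sum_Ak_A=2^{n-d}$. A second application of Cauchy--Schwarz bounds the sum of the right-hand sides by $2^d\sqrt{2^{n-d}(2s+\epsilon2^{n-d})}$. Dividing by $2^n$ gives the statement.
\end{proof}

\begin{corollary}\label{cor:main}
There is a constant $C$ such that, for all sufficiently large $n$ and all $0<\epsilon\le\frac12$, some function $f\colon\Q^n\to\Q$ computable in time polynomial in $n$ has the following property. Every $g$ computed by a strongly read-once linear BP of size at most $2^{n-C\log^{60}(n/\epsilon)}$ satisfies $\dist(f,g)\ge\frac12-\epsilon$.
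\end{corollary}
\begin{proof}
Take $f$ from Theorem~\ref{thm:main} with bias $\epsilon^2$, and let $d$ be its dimension. For a suitable $C$, the size is at most $\epsilon^22^{n-d-1}$. If $d\ge n$, there is no program of this size. Otherwise Theorem~\ref{thm:avg} gives $\bias(f+g)\le\sqrt2\,\epsilon$, and $\dist(f,g)\ge(1-\bias(f+g))/2$.
\end{proof}

In particular, for every constant $c$ we get size $2^{n-\polylog n}$ with advantage $2^{-\log^cn}$. For every constant $0<\delta<1$ we get size $2^{n-n^\delta}$ with advantage $2^{-\Omega(n^{\delta/60})}$.

\section{Conclusion}

We leave the following questions open.

\begin{itemize}
\item \emph{Optimal bias.} Can the dimension be lowered to $\log(1/\epsilon)\cdot\polylog n$, or even to $O(\log(n/\epsilon))$?

\item \emph{General read-once BPs.} The set $B$ is sparse, so Theorem~\ref{thm:general} says nothing about the average case. Is there an explicit function that is hard on average for this model under the uniform distribution?

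\item \emph{Weakly read-once BPs.} Is there an explicit function that requires size $2^{n-o(n)}$, even in the worst case?
\end{itemize}

\end{document}
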